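\documentclass[11pt, a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\title{Universal noncommutative torsors and the Hodge theory of Nichols algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Thm}[Lem]{Theorem}
\theoremstyle{definition}
\newtheorem{Rem}[Lem]{Remark}

\newcommand\pf{\begin{proof}}
\newcommand\epf{\end{proof}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\add{\operatorname{add}}
\newcommand\gr{\operatorname{gr}}
\newcommand\id{\operatorname{id}}
\newcommand\CC{\mathbb C}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
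\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cV{\mathcal V}
\newcommand\cY{\mathcal Y}
\newcommand\Ygr{\mathcal Y^{\mathrm{gr}}}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\noindent
{\sc Abstract}.
\emph{Let $H$ be a finite-dimensional complex Hopf algebra whose coradical $K$ is a Hopf subalgebra with a unitary category of Yetter--Drinfeld modules. We prove that the scheme of two-cocycles of $H$ is smooth. For each $K$-Galois object $E$ we construct an $H$-Galois extension of a polynomial algebra that is universal among the central $H$-Galois extensions containing $E$. The $H$-Galois objects are therefore classified by finitely many vector spaces, each taken modulo a finite group. We also show that $H$ is a cocycle deformation of the bosonization of a Nichols algebra. The proofs rest on a realization of the projective modules over the Drinfeld double of a Nichols algebra as nearby cycles of Hodge modules.}

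\bigskip
\noindent
{\sc Key Words:}
Hopf algebra, Galois extension, cocycle, Nichols algebra, perverse sheaf, Hodge module

\bigskip
\noindent
{\sc Mathematics Subject Classification (2020):}
16T05, 16S80, 16E40, 18M15, 32S35

\section*{Introduction}

Let $H$ be a finite-dimensional complex Hopf algebra. A central $H$-Galois extension of a commutative algebra $R$ is a noncommutative counterpart of a torsor over the spectrum of $R$. For $R=\CC$ it is called a Galois object, and it is a twisted algebra ${}^{\alpha}H$ for some two-cocycle $\alpha$. Aljadeff and Kassel \cite{AK} attached to each Galois object a versal family whose fibres are its forms. They regarded this as a step towards \emph{universal} extensions, in the classification project begun in \cite{KS} and earlier work of Kassel, and they left open whether such extensions exist. The geometric fibres of their family are all isomorphic, whereas the Galois objects of a non-semisimple Hopf algebra usually vary in continuous families.

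We construct universal extensions for the following class. Say that $H$ has \emph{unitary coradical} if its coradical $K$ is a Hopf subalgebra and the fusion category of Yetter--Drinfeld modules over $K$ admits a unitary structure. The second condition holds when $K$ is a group algebra, the dual of a group algebra, a Kac algebra, or weakly group-theoretical \cite{Ga}, \cite{GHR}. We know of no semisimple Hopf algebra for which it fails.

Our main result (Theorem~\ref{universal}) is the following. \emph{If $H$ has unitary coradical and $E$ is a $K$-Galois object, there is an $H$-Galois extension $\cA_E$ of a polynomial algebra $S_E$ such that every central $H$-Galois extension of a commutative algebra $R$, equipped with a comodule algebra morphism from $E$, is obtained from $\cA_E$ by a unique specialization $S_E\to R$.} There are finitely many $E$, and the set of isomorphism classes of $H$-Galois objects is
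$$\coprod_E \ H^2(H_E,\CC)/\Aut(E)\, ,$$
where $H_E$ is a graded cocycle deformation of $H$ and $\Aut(E)$ is a finite group acting linearly. The essential point is that deformations of Galois objects are unobstructed, although the obstruction space $H^3(H_E,\CC)$ need not vanish.

To reduce to graded Hopf algebras we prove a structure theorem (Theorem~\ref{structure}): \emph{a Hopf algebra with unitary coradical $K$ is a cocycle deformation of the bosonization of a Nichols algebra over $K$}. It comes from a parity property of every finite Nichols algebra in a nondegenerate unitary braided fusion category: no simple object occurs in its homology in both an even and an odd degree (Theorem~\ref{parity}). The same property proves the conjecture of Etingof, Gelaki, Nikshych and Ostrik that pointed finite tensor categories are generated by objects of length two.

No classification of Nichols algebras is used. By means of a theorem of Kapranov and Schechtman \cite{KaS}, we identify the tensor product of two simple modules over the Drinfeld double with a sheaf of nearby cycles. Every indecomposable projective module is a summand of such a product, so Saito's theory applies to projective modules. The hard Lefschetz property then gives the absence of obstructions. The Hodge--Riemann relations, combined with the symmetry of the trace on the double, give the parity.

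Galois objects have been determined for particular families, starting with the Taft algebras \cite{Mas}. Meir \cite{Me1} proved that their isomorphism classes always form an affine variety, and computed it in examples. A method for constructing them by deforming the relations of a Nichols algebra is given in \cite{AAGMV}. It requires checking that the deformed algebras are nonzero, which Angiono and Garc\'{\i}a Iglesias \cite{AG} did for diagonal braidings using their classification. The literature on the structure theorem deals mostly with pointed Hopf algebras, for which generation in degree one was conjectured in \cite{AS}. It proceeds case by case: see \cite{An}, \cite{AG} for abelian groups and \cite{AHV}, \cite{AGu} for recent nonabelian cases.

Several of our tools are borrowed. Describing tensor products by nearby cycles goes back, for small quantum groups, to \cite{BFS}. Deducing linear resolutions from purity follows \cite{BGS}, and our smoothness argument is a form of the $T^1$-lifting principle of Ran and Kawamata \cite{Kaw}. Weights on the sheaves of \cite{KaS} also appear in \cite{Ma}.

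Here is the plan. Section~\ref{prelim} collects facts on Yetter--Drinfeld modules, which Section~\ref{sheaves} translates into perverse sheaves. In Section~\ref{weights} we put Hodge structures on projective modules. We draw two consequences in Sections~\ref{sec-parity} and~\ref{sec-add}. The structure theorem is proved in Section~\ref{sec-structure} and the universal extension is built in Section~\ref{sec-universal}. Section~\ref{Sweedler} compares it with the family of \cite{AK} for the Sweedler algebra.

\section{Preliminaries}\label{prelim}

The ground field is $\CC$. We refer to \cite{Mo} for Hopf algebras and to \cite{EGNO} for tensor categories.

\subsection{Yetter--Drinfeld modules}

Fix a nondegenerate braided fusion category $\cC$ which is unitary. Its braiding $c$ is then unitary \cite{Ga}, and its twist has finite order by Vafa's theorem. Fix an object $V$ whose Nichols algebra $B=\mathfrak B(V)=T(V)/\mathfrak r$ has finite length. For a graded $B$-module $M$ in $\cC$ we set $\Tor_j(M)=\Tor_j^B(\one,M)$; this is a graded object of $\cC$. In particular,
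$$\Tor_0(\one)=\one\, ,\qquad \Tor_1(\one)=V\, ,\qquad \Tor_2(\one)=\mathfrak r/(V\mathfrak r+\mathfrak rV)\, .$$

Let $\cY$ be the braided category of Yetter--Drinfeld modules of finite length over $B$ in $\cC$ \cite{Bes}, and $\Ygr$ the category of $\mathbb Z$-graded ones. If $\cC$ is the category of Yetter--Drinfeld modules over a Hopf algebra $K$, then $\cY$ is that of $B\# K$. Unless otherwise stated, \emph{module} means an object of $\Ygr$, and $\Hom$ and $\Ext$ are taken in $\Ygr$. The corresponding spaces in $\cY$ are obtained by summing over all shifts of the grading.

The functor forgetting the coaction has an exact right adjoint $I$, where $I(M)=B\otimes M$ has the cofree coaction and the adjoint action. Hence projective modules are projective over $B$. For a simple object $\nu$ of $\cC$ and $a\in\mathbb Z$, let $\nabla(\nu,a)$ be the image under $I$ of $\nu$, placed in degree $a$ with trivial action. By adjunction,
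\begin{equation}\label{adj}
\Ext^j\bigl(M,\nabla(\nu,a)\bigr)\cong\Hom_{\cC}\bigl(\Tor_j(M)_a,\nu\bigr)\, .
\end{equation}
Every nonzero submodule of $\nabla(\nu,a)$, graded or not, contains the object $\nu$ of coinvariants. So $\nabla(\nu,a)$ has the simple socle $L(\nu,a)=B\cdot\nu$. By \eqref{adj} every simple module is of this form, and likewise in $\cY$. We have $\Tor_0(L(\nu,a))=\nu$, in degree $a$.

\subsection{A simple projective module}\label{enlarge}

Let $p$ be an odd prime and $\zeta$ a primitive $p$-th root of unity. The Drinfeld center $\mathcal D$ of the category of $\mathbb Z/p$-graded vector spaces has invertible objects $\xi,\eta$ of order $p$, with trivial self-braidings and with double braiding $\zeta$. Set $\cC'=\cC\boxtimes\mathcal D$ and $V'=V\boxtimes\xi$. The Nichols algebra of $V'$ is $\bigoplus_n B_n\boxtimes\xi^n$. The functor
\begin{equation}\label{embed}
M\longmapsto\bigoplus_n M_n\boxtimes\xi^n
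\end{equation}
identifies $\Ygr$ with a sum of blocks of the analogous category for $(\cC',V')$. It is braided and sends $\nabla(\nu,a)$ to $\nabla(\nu\boxtimes\xi^a,a)$.

\begin{Lem}\label{simpleproj}
For large $p$, the module $X=\nabla(\eta,1)$ attached to $(\cC',V')$ is simple and projective, with or without its grading.
\end{Lem}

\pf
The action on the lowest component of $X$ is given by the map
$$B\to B\, ,\qquad b\mapsto\sum\zeta^{\pm\deg b_{(2)}}\,b_{(1)}\,\mathcal S(b_{(2)})\, ,$$
where $\mathcal S$ is the antipode. This map is a polynomial in $\zeta^{\pm1}$ whose constant term is the identity, so it is invertible for all but finitely many $\zeta$. Then $X$ is free over the Nichols algebra on its lowest component; in particular it is simple. For any module $M$ we have $M\otimes X\cong I(M\otimes\eta)$ up to a shift, so $\Ext^1(X,M\otimes X)=0$ by adjunction and freeness. Thus $X\otimes X^*$ is projective, and so is $X$, which is a summand of $X\otimes X^*\otimes X$. The same proof works without gradings.
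\epf

\emph{From here to the end of Section~\ref{sec-add}, except in Theorem~\ref{parity}, we replace $(\cC,V)$ by $(\cC',V')$.} If $L$ is simple and $Y$ is a simple submodule of $X^*\otimes L$, then $X\otimes Y$ is projective and maps onto $L$. So every indecomposable projective module is a summand of some $X\otimes Y$ with $Y$ simple.

\subsection{The trace and the operator $N$}

The category $\cY$ is a nondegenerate braided finite tensor category \cite{Sh}, hence unimodular \cite{ENO}. Drinfeld's natural isomorphism $u_M:M\to M^{**}$ satisfies $u_M\otimes u_{M'}=u_{M\otimes M'}\,c^2$. By \cite{FSS}, a unimodular finite tensor category whose double dual is isomorphic to the identity functor is the module category of a symmetric algebra. So projective and injective objects coincide, and there are linear forms $t$ on $\End_{\cY}(Q)$, for $Q$ projective, such that
$$t(fg)=t(gf)\qquad (f:Q\to Q',\ g:Q'\to Q)$$
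and such that the pairing $(f,g)\mapsto t(fg)$ is nondegenerate.

By \cite{ENO} there is also a monoidal isomorphism $M^{****}\cong M$. Composing it with $u_{M^{**}}u_M$ gives an automorphism $\vartheta$ of the identity functor. Set $N=-\frac12\log\vartheta_{\mathrm u}$, where the subscript denotes the unipotent part. This is a nilpotent endomorphism of the identity functor, and
\begin{equation}\label{Nprim}
N_{M\otimes M'}=N_M\otimes\id+\id\otimes N_{M'}+\log(c^2)_{\mathrm u}\, .
\end{equation}
It vanishes on semisimple modules. It preserves gradings, since by \eqref{Nprim} it does so on the modules $X\otimes Y$ above.

\begin{Lem}\label{nabla}
The module $\nabla=\nabla(\nu,a)$ has a simple top and is annihilated by $N$. If $Q\to\nabla$ is an epimorphism, the image of $\Ker N_Q$ contains the socle of $\nabla$.
\end{Lem}

\pf
By \eqref{adj}, $\End(\nabla)=\CC$, so $N_\nabla=0$. By the Hopf module theorem, the top component $B_{\mathrm{top}}$ is invertible, and the comodule $\nabla$ is a free $B^*$-module on the simple object $B_{\mathrm{top}}\otimes\nu$. A proper graded submodule is therefore zero in the top degree, which proves that the top of $\nabla$ is simple. Moreover $Q\to\nabla$ splits as a morphism of graded comodules, so $\nu$ lifts to the coinvariants of $Q$. The submodule $B\cdot\nu$ of $Q$ maps onto the socle of $\nabla$. It is killed by $N$, being generated by its lowest component, which is simple.
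\epf

\section{Factorizable sheaves}\label{sheaves}

\subsection{The theorem of Kapranov and Schechtman}

Let $\Sym^n$ be the space of effective divisors of degree $n$ on $\CC$, stratified by multiplicities. Let $i$ be the inclusion of the divisor $n\cdot0$. The \emph{diagonal} is the line of divisors $n\cdot z$.

Let $\cV$ be a $\CC$-linear abelian braided category with biexact tensor product. A \emph{factorizable sheaf} is a sequence of $\cV$-valued perverse sheaves $\cR_n$ on the stratified spaces $\Sym^n$, with $\cR_0=\one$, together with coherent isomorphisms $\cR_{m+n}\cong\cR_m\boxtimes\cR_n$. These are given over the open sets of divisors having $m$ points in one disc and $n$ points in a disjoint disc.

Objects of $\cV$ attached to distinct points of $\CC$ define, through the braiding, a local system whose fibre is their tensor product. We follow the Koszul sign rule of \cite{KaS}, which does not affect unitarity.

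\begin{Thm}[{\cite[Theorems 3.3.1 and 3.3.3]{KaS}}]\label{KSthm}
There is an equivalence $R\mapsto(\cR_n)$ between the graded bialgebras $R=\bigoplus_{n\geq0}R_n$ in $\cV$ with $R_0=\one$ and the factorizable sheaves, such that
$$H^{-j}(i^*\cR_n)\cong\Tor_j^R(\one,\one)_n\, .$$
It sends the Nichols algebra of $V$ to the intermediate extensions $\cB_n$ of the local systems with fibres $V^{\otimes n}$.
\end{Thm}

The sheaves $\cR_n$ are explicit complexes built from the structure maps of $R$. The equivalence therefore commutes with exact braided functors.

\subsection{Factorizable modules}

Apply the theorem to the category of objects of $\cC$ with an extra grading in $\{0,1\}$, where components of extra degree $2$ in a tensor product are discarded. By the braided form of Radford's theorem \cite{Bes}, the bialgebras whose part of extra degree $0$ is $B$ are the bosonizations $(\one\oplus M)\#B$. Here $M$ is a Yetter--Drinfeld module in positive degrees, possibly with infinitely many nonzero components.

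We obtain an equivalence $M\mapsto(\cM_n)$ between such modules and \emph{factorizable modules}. These are sequences of $\cC$-valued perverse sheaves with coherent local isomorphisms
\begin{equation}\label{fact}
\cM_{m+n}\cong(\cM_m\boxtimes\cB_n)\oplus(\cB_m\boxtimes\cM_n)\, .
\end{equation}
Kernels and cokernels of factorizable modules are computed termwise, so each functor $M\mapsto\cM_n$ is exact. The part of extra degree $1$ of the bar complex of $(\one\oplus M)\#B$ is the two-sided bar complex of the bimodule $M\otimes B$, shifted by one. Hence
\begin{equation}\label{stalk}
H^{-1-j}(i^*\cM_n)\cong\Tor_j(M)_n\, .
\end{equation}
By \eqref{fact}, the first nonzero sheaf $\cM_a$ is supported on the diagonal. By \eqref{stalk}, $a$ is the lowest degree of $M$, and the fibre of $\cM_a$ is $M_a$.

Let $\lambda$ be simple in $\cC$ and $a\geq1$. On $\CC\times\Sym^r$ take the intermediate extension of the local system with fibre $\lambda\otimes V^{\otimes r}$. Its direct images under the finite maps $(z,D)\mapsto az+D$ form a factorizable module $\cL(\lambda,a)$.

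\begin{Lem}\label{simples}
(a) The factorizable module $\cL(\lambda,a)$ corresponds to $L(\lambda,a)$.

(b) If $M$ has finite length and all $\cM_n$ are semisimple, then $M$ is semisimple.
\end{Lem}

\pf
(a) The sheaf $\cL(\lambda,a)_{a+r}$ is an intermediate extension from the stratum $\Sigma_r$ of divisors $az+x_1+\cdots+x_r$ with distinct points. A nonzero factorizable submodule is therefore nonzero on some $\Sigma_r$. By \eqref{fact} it is nonzero in degree $a$, so it contains $\lambda$. By \eqref{fact} again it is everything on each $\Sigma_r$, hence everywhere. Thus $\cL(\lambda,a)$ is simple, with lowest component $\lambda$ in degree $a$.

(b) By (a), a composition factor of lowest degree $a$ contributes to $\cM_n$ only constituents whose support has dimension $n-a+1$. The decomposition of the $\cM_n$ by dimension of support is compatible with \eqref{fact}. So we may assume that all composition factors have the same lowest degree $a$. Then $M$ is generated by $M_a$, and $M\to I(M_a)$ is injective, since its kernel vanishes in degree $a$. Hence $M$ is the socle of $I(M_a)$.
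\epf

\subsection{Tensor products as nearby cycles}\label{nearby}

Let $\lambda,\mu$ be simple in $\cC$ and $a,b\geq1$. On $\CC^2\times\Sym^r$ let $\cI_r$ be the intermediate extension of the local system with fibre $\lambda\otimes\mu\otimes V^{\otimes r}$. Set
$$f(z,w,D)=z-w\, ,\qquad\pi(z,w,D)=az+bw+D\, .$$
Let $\psi$ be the perverse nearby cycle functor of $f$, with all eigenvalues. The sheaves $\cP_{a+b+r}=\pi_*\psi\,\cI_r$ form a factorizable module, because $\psi$ is local and commutes with exterior products.

\begin{Prop}\label{tensor}
The factorizable module $\cP$ corresponds to $L(\lambda,a)\otimes L(\mu,b)$. The monodromy of $\psi$ corresponds to $c^{\pm2}$, where the sign depends only on orientation conventions.
\end{Prop}

\pf
We use Beilinson's description of nearby cycles as a kernel \cite{Be}. Write $L=L(\lambda,a)$ and $L'=L(\mu,b)$.

\emph{Step 1: an auxiliary bialgebra.} Let $\cV$ be the category of objects of $\cC$ with an extra bigrading in $\{00,10,01,11\}$ and an automorphism $\theta$ of the component $10$. In tensor products the other bidegrees are discarded. The braiding is that of $\cC$, except that on $M_{10}\otimes M'_{01}$ it is composed with $\theta\otimes\id$.

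Let $J=\CC[\theta]/(q)$, where $q(0)\neq0$, and let $j$ be the inclusion of $\{f\neq0\}$. Place $\lambda\otimes J$ in bidegree $10$ and $\mu$ in bidegree $01$. The intermediate extension to $\{f\neq0\}$ of the local system with fibre $(\lambda\otimes J)\otimes\mu\otimes V^{\otimes r}$ is $\cI^J_r=j^*\cI_r\otimes f^*\mathcal J$, where $\mathcal J$ has fibre $J$ and monodromy $\theta^{\pm1}$. The four components
$$\cB\, ,\qquad\cL(\lambda,a)\otimes J\, ,\qquad\cL(\mu,b)\, ,\qquad(\pi_*j_!\,\cI^J_r)_r$$
form a factorizable sheaf $\cR$ with values in $\cV$. Indeed, over a pair of discs, the four ways of distributing $z$ and $w$ give the four terms of bidegree $11$ of the exterior product. Let $R$ be the corresponding bialgebra.

\emph{Step 2: $R$ is a tensor algebra.} Set $M=(L\otimes J)\oplus L'$ and $R'=T(M)\#B$. By Lemma~\ref{simples} there is a bialgebra morphism $R'\to R$ which is bijective in bidegrees $00$, $10$, $01$. The bar complex of $R$ is acyclic in bidegree $11$, because $j_!$ has zero stalk at the origin. So is that of $R'$, by the exact sequence
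$$0\to R'\otimes_BM\to R'\otimes_B\one\to\one\to0\, .$$
Suppose that $R'\to R$ is bijective in degrees $<n$. In degree $n$ and bidegree $11$, these two acyclic complexes agree except possibly in their last terms, which are the components of $R'$ and $R$. Hence these agree too, and $R'\cong R$ by induction.

\emph{Step 3: the primitive part.} For a module $Z$ placed in bidegree $11$, consider the bialgebra morphisms $(\one\oplus Z)\#B\to R$ which are the identity on $B$. As a functor of $Z$, they are represented by the primitive part of $T(M)$ in bidegree $11$, which is isomorphic to
\begin{equation}\label{kerc}
\Ker\bigl(c^2\otimes\theta-1\ \text{ on }\ L\otimes L'\otimes J\bigr)\, .
\end{equation}
On the side of sheaves, consider a divisor $az+bw+x_1+\cdots+x_r$ with distinct points. All its multiplicities are less than $a+b$, and $\cR$ has no component of bidegree $11$ in degrees less than $a+b$. By factorization, any morphism as above vanishes in bidegree $11$ near this divisor. Since $\pi_*j_{!*}\cI^J_r$ is an intermediate extension from the set of these divisors, the morphism factors through
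$$\cK_{a+b+r}=\pi_*\Ker\bigl(j_!\,\cI^J_r\to j_*\,\cI^J_r\bigr)\, .$$
Conversely, $\cB\oplus\cK$ is a factorizable subsheaf of $\cR$. So $\cK$ corresponds to \eqref{kerc}, compatibly with the action of $\theta$ on $J$.

\emph{Step 4: conclusion.} Let $T$ be the monodromy of $\psi$. The kernel of $j_!\to j_*$ is naturally the kernel of $T-1$ on nearby cycles. Thus $\cK$ is the kernel of $T^{\pm1}\otimes\theta-1$ on $\cP\otimes J$. For any automorphism $g$, the kernel of $g\otimes\theta-1$ is naturally $\Ker q(g^{-1})$, with $\theta$ acting as $g^{-1}$. Hence $\Ker q(T^{\mp1})\subset\cP$ corresponds to $\Ker q(c^{-2})\subset L\otimes L'$. For sufficiently divisible $q$ the latter is all of $L\otimes L'$. The former then has a length independent of $q$, and so it is all of $\cP$.
\epf

\section{Weights on projective modules}\label{weights}

\subsection{Hodge structures on modules}

We use Saito's mixed Hodge modules with real coefficients \cite{Sa1}, \cite{Sa2}. A $\cC$-valued perverse sheaf is a family of complex perverse sheaves indexed by the simple objects of $\cC$. We regard each as a real perverse sheaf with an action of $\CC$, and we require this action to be by morphisms of Hodge modules. We need the following facts.

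(H1) The intermediate extension of a unitary local system with quasi-unipotent local monodromies, on a variety of dimension $d$, is a polarized Hodge module of weight $d$. Polarized Hodge modules are preserved by finite direct images, are semisimple as perverse sheaves, and are orthogonal sums of their components with strict support.

(H2) If $\cI$ is polarized of weight $w$, then $\psi\,\cI$ is a mixed Hodge module. Its weight filtration is the monodromy filtration of $\log T_{\mathrm u}$ centred at $w-1$. It carries a perfect pairing $\langle\ ,\ \rangle$ for which $\log T_{\mathrm u}$ is skew, and $\langle\,\cdot\,,(\log T_{\mathrm u})^k\,\cdot\,\rangle$ polarizes the primitive part of weight $w-1+k$. The constructions in (H1) and (H2) are local for the analytic topology and commute with exterior products by polarized Hodge modules.

(H3) Inverse images do not increase weights, and direct images do not decrease them.

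(H4) The morphisms between the perverse sheaves underlying two mixed Hodge modules form a mixed Hodge structure, namely $H^0$ of the internal Hom. So do the germs of such morphisms at a point, and this structure depends only on the analytic germs of the modules. Composition, evaluation, duality, exterior products and passage to germs respect these structures.

By (H1), $\cB_n$ is polarized of weight $n$. A \emph{Hodge object} is a module $M$ in positive degrees with a structure of mixed Hodge module on each $\cM_n$, such that the isomorphisms \eqref{fact} are isomorphisms of analytic mixed Hodge modules. The sheaves $W_{k+n}\cM_n$ then define a submodule $W_kM$. We say that $M$ is pure of weight $k$ if $W_kM=M$ and $W_{k-1}M=0$. We give $\Tor_j(M)_n$ the mixed Hodge structure coming from \eqref{stalk}, and we lower its weights by $n-1$.

\begin{Lem}\label{hodge}
Let $M,M'$ be Hodge objects.

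(a) The space $\Hom(M,M')$ has a mixed Hodge structure compatible with composition and evaluation. A morphism lies in $W_k$ if and only if it maps $W_lM$ into $W_{l+k}M'$ for all $l$.

(b) If $M$ is pure of weight $k$, it is semisimple, and $\Tor_j(M)$ is pure of weight $k-j$.
\end{Lem}

\pf
(a) The finite-dimensional space $\Hom(M,M')$ is the subspace of $\prod_n\Hom(\cM_n,\cM'_n)$ defined by compatibility with \eqref{fact}. This can be tested on germs, so by (H4) it is cut out by morphisms of mixed Hodge structures. The morphisms shifting $W$ by $k$ form a substructure $W'_k$. The quotient $W'_k/W'_{k-1}$ embeds into $\bigoplus_l\Hom(\gr_lM,\gr_{l+k}M')$, which is pure of weight $k$. Hence $W'=W$.

(b) Semisimplicity follows from (H1) and Lemma~\ref{simples}. The stratification of $\Sym^n$ is conic, so $i^*\cM_n\cong R\Gamma(\Sym^n,\cM_n)$. This complex is pure by (H3).
\epf

Deligne's splitting of the weight filtration is functorial and compatible with tensor products. Through it we regard all these complex vector spaces as graded by weight, and we identify them with their associated graded spaces.

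\subsection{The algebra $\Gamma$}\label{Gamma}

Let $P$ be a finite direct sum of modules $X\otimes L(\mu,b)$ with $b\geq1$, where $X$ is the module of Lemma~\ref{simpleproj}. We call such a $P$ \emph{admissible}. It is projective. Given finitely many projective modules, after shifting them all by a large integer we can find an admissible $P$ such that they belong to $\add P$, the class of summands of sums of copies of $P$.

By Proposition~\ref{tensor} and (H2), each $X\otimes L(\mu,b)$ is a Hodge object, and $W$ is the monodromy filtration of $N$ centred at $-b$. We tensor it with $\CC$, equipped with the polarized real Hodge structure of types $(b,0)$ and $(0,b)$. Then $P$ is a Hodge object, and $W$ is the monodromy filtration of $N$ centred at $0$.

Set $\Gamma=\End(P)$. Its elements commute with $N$, hence preserve $W$. Writing $\Gamma_m$ for the part of weight $-m$, we get a graded algebra
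$$\Gamma=\bigoplus_{m\geq0}\Gamma_m\qquad\text{with $N\in\Gamma_2$ central.}$$
The factorization isomorphisms of our local systems are isometries. So the pairings of (H2) are compatible with \eqref{fact}, and the adjoint $x^*$ of an element $x\in\Gamma$ lies in $\Gamma$. On the graded algebra, $x\mapsto x^*$ induces a $\CC$-antilinear anti-involution which preserves degrees. It commutes with the Weil operator $C$, which is a $\CC$-linear algebra automorphism. We have
\begin{equation}\label{rules}
N^*=-N\, ,\qquad C(N)=N\, ,\qquad C^2=(-1)^m\ \text{ on }\ \Gamma_m\, .
\end{equation}

By Lemma~\ref{hodge}, $\gr P$ is semisimple and $\Gamma$ acts faithfully on
$$U=\bigoplus_kU_k\, ,\qquad U_k=\bigoplus_{\nu,n}\Hom\bigl(L(\nu,n),\gr_kP\bigr)=\bigoplus_{\nu,n}\Hom_{\cC}\bigl(\nu,\Tor_0(\gr_kP)_n\bigr)\, .$$
By Lemma~\ref{simples}, the part of index $n$ is the fibre of the component of $\gr\cP_n$ with strict support the diagonal. By (H1) and (H2), $N^k:U_k\to U_{-k}$ is bijective, and
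\begin{equation}\label{HR}
\langle v,N^kCv\rangle>0\qquad\text{for all nonzero $v\in U_k$ with $N^{k+1}v=0$.}
\end{equation}
For \eqref{HR} we may have to change the sign of the pairing for some $n$, which does not alter adjoints. We may also have to replace $N$ by $-N$. This last sign is the same for all $n$ and all $P$; we fix it once and for all, which only affects a sign in \eqref{Nprim}.

The algebra $\Gamma_0$ acts faithfully on the sum of the primitive subspaces of $U$. It is stable under adjunction for the scalar product \eqref{HR}, the adjoint of $x$ being $C(x^*)$. So it is a finite-dimensional $C^*$-algebra. The circle group defining its Hodge structure acts by inner $*$-automorphisms. We can therefore decompose $1$ into orthogonal primitive idempotents $e\in\Gamma_0$ which are of type $(0,0)$ and satisfy $e^*=e$. The letters $e,e'$ will denote members of this family.

The module $eP$ is indecomposable projective. Let $L_e$ be its top and $\ell_e$ the largest integer such that $N^{\ell_e}e\neq0$. The highest graded piece $e\gr_{\ell_e}P$ is a nonzero semisimple quotient of $eP$, so it is $L_e$. Thus $L_e$ is a pure Hodge object of weight $\ell_e$. Its inclusion in $\gr P$ is a primitive vector $v_e\in U_{\ell_e}$.

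\begin{Prop}\label{HL}
(a) The map $x\mapsto xv_e$ is an isomorphism from $\Gamma_me$ onto $\Hom(L_e,\gr_{\ell_e-m}P)$.

(b) The map $N^k:e'\Gamma_{\ell_e-k}\,e\to e'\Gamma_{\ell_e+k}\,e$ is bijective for all $k\geq0$.

(c) The integer $\ell_e$ is constant on each block of $\Gamma$.

(d) The socle of $eP$ is isomorphic to $L_e$, and $t(N^{\ell_e}e)\neq0$.
\end{Prop}

\pf
Since $P$ is projective, $\Gamma e=\Hom(eP,P)$ has a filtration by graded subspaces with quotients $\Hom(eP,\gr_kP)$. A nonzero morphism $eP\to\gr_kP$ factors through $L_e=e\gr_{\ell_e}P$. By Lemma~\ref{hodge}\,(a) it has weight exactly $k-\ell_e$. This gives (a), and (b) follows from the corresponding property of $U$.

By (b), the degrees occurring in $e'\Gamma e$ are symmetric about $\ell_e$. The involution $*$ exchanges $e'\Gamma e$ and $e\Gamma e'$, whence (c).

The image of $N^{\ell_e}$ on $eP$ is isomorphic to $e\gr_{\ell_e}P$, so it is the simple socle of the indecomposable injective module $eP$. In $\cY$, every noninvertible endomorphism of $eP$ kills this socle. As the trace pairing is nondegenerate, $t(N^{\ell_e}e)\neq0$.
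\epf

\subsection{Linear resolutions}

Write $h(M)=\Hom(P,M)$, a right $\Gamma$-module. Thus $h(L_e)\cong e\Gamma_0$, in degree $0$. By Proposition~\ref{HL}\,(d), for $Q\in\add P$ the left module $h(Q)^*$ is projective, and $\Hom(M,Q)=\Hom_\Gamma(h(M),h(Q))$ for all $M$. Hence, if $M$ has an injective resolution whose terms of index $\leq k+1$ lie in $\add P$, then for every simple module $L$,
\begin{equation}\label{dual}
\Ext^j(L,M)^*\cong\Tor_j^\Gamma\bigl(h(L),h(M)^*\bigr)\qquad(j\leq k)\, .
\end{equation}

Say that $P$ is \emph{$k$-adapted} to $\nabla=\nabla(\nu,a)$ if $\add P$ contains the following finitely many modules: the projective cover of $\nabla$; the terms of index $\leq k+1$ of its minimal injective resolution; and, for each simple module in the socle of these terms, the terms of index $\leq k+2$ of its minimal projective resolution.

\begin{Prop}\label{linear}
Let $P$ be $k$-adapted to $\nabla=\nabla(\nu,a)$, and let $e$ be such that $L_e\cong L(\nu,a)$. Then $\Theta=h(\nabla)^*$ is a graded quotient of $\Gamma e$. Moreover:

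(a) $\Tor_j^\Gamma(\Gamma_0,\Theta)$ is concentrated in degree $j$ for $j\leq k$;

(b) $\Theta$ has a simple socle, which lies in degree $\ell_e$.
\end{Prop}

\pf
By \eqref{adj}, $\Theta=\Hom_{\cC}(\nu,\Tor_0(P)_a)$, a mixed Hodge structure. The functor $\Tor_0$ is right exact. So by Lemma~\ref{hodge}\,(b), $\gr\Theta$ is a quotient of $\Hom(L_e,\gr P)\cong\Gamma e$. Degree $m$ corresponds here to weight $\ell_e-m$.

(a) Suppose that $\Tor_j^\Gamma(h(L),\Theta)\neq0$ for $L=L_{e'}$. Then $e$ and $e'$ lie in the same block, so $\ell_{e'}=\ell_e$. By \eqref{dual}, $L$ is one of the simple modules named in the definition of adaptedness. The bar complex
$$\cdots\to h(L)\otimes\Gamma\otimes P\to h(L)\otimes P\to L\to0$$
is a complex of Hodge objects. It is exact in degrees $\leq k+1$, as one sees by computing $\Tor^\Gamma(h(L),P)$ from the image under $h$ of the minimal projective resolution of $L$. Its terms other than $L$ are projective over $B$. The long exact sequences of the stalks \eqref{stalk} therefore give an isomorphism of mixed Hodge structures
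$$\Tor_j^\Gamma\bigl(h(L),\Theta\bigr)\cong\Hom_{\cC}\bigl(\nu,\Tor_j(L)_a\bigr)\, .$$
By Lemma~\ref{hodge}\,(b), the right-hand side is pure of weight $\ell_e-j$.

(b) Let $e'P$ be the projective cover of $\nabla$, which is indecomposable by Lemma~\ref{nabla}. Then $h(\nabla)$ is a quotient of $e'\Gamma$, so $\Theta$ has a simple socle. Let $d$ be its degree. Since $N\Theta=0$, Proposition~\ref{HL}\,(b) gives $d\leq\ell_e$. Choose a homogeneous surjection $e'\Gamma\to h(\nabla)$. It vanishes in degrees $>d$. By Lemma~\ref{nabla} it does not vanish on the kernel of $N$, and this kernel lies in degrees $\geq\ell_{e'}=\ell_e$. Hence $d=\ell_e$.
\epf

\section{The parity theorem}\label{sec-parity}

For $\nu$ simple in $\cC$, let $Q$ be the projective cover of $L(\nu,0)$ in $\cY$, and let $\ell$ be maximal such that $N_Q^\ell\neq0$. By Proposition~\ref{HL}\,(d) we may set
$$\chi(\nu)=t(N_Q^\ell)\,/\,|t(N_Q^\ell)|\, .$$
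For admissible $P$ we write $\chi(e)=\chi(\nu)$ when $L_e\cong L(\nu,a)$. This is the argument of $t(N^{\ell_e}e)$, since $t$ and $N$ do not depend on gradings.

\begin{Lem}\label{sign}
If $e'\Gamma_me\neq0$, then $\chi(e')=(-1)^m\chi(e)$.
\end{Lem}

\pf
Let $\ell=\ell_e=\ell_{e'}$. By Proposition~\ref{HL}\,(b), after lowering $m$ by an even number we may assume that $m\leq\ell$ and that there is a nonzero $x\in e'\Gamma_me$ with $N^{\ell-m+1}x=0$. Since $e\Gamma_{2\ell}\,e=\CC N^\ell e$, there is a scalar $\gamma$ with
\begin{equation}\label{g1}
x^*\,C(x)\,N^{\ell-m}=\gamma\,N^\ell e\, .
\end{equation}
By \eqref{rules}, the antilinear map $y\mapsto C(y^*)$ multiplies both the left-hand side and $N^\ell e$ by $(-1)^\ell$. So $\gamma$ is real. The vector $xv_e$ is nonzero and primitive, so by \eqref{HR},
$$0<\langle xv_e,N^{\ell-m}C(xv_e)\rangle=\gamma\,\langle v_e,N^\ell Cv_e\rangle\, .$$
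Hence $\gamma>0$. The same argument applied to $x^*$ gives $x\,C(x^*)\,N^{\ell-m}=\gamma'N^\ell e'$ with $\gamma'>0$. Applying $C$ to this equality, we obtain
\begin{equation}\label{g2}
(-1)^m\,C(x)\,x^*\,N^{\ell-m}=\gamma'\,N^\ell e'\, .
\end{equation}
As $t$ is symmetric, \eqref{g1} and \eqref{g2} give $\gamma'\,t(N^\ell e')=(-1)^m\gamma\,t(N^\ell e)$.
\epf

\begin{Prop}\label{chi}
If $\nu$ occurs in $\Tor_j(L(\lambda,b))$, then $\chi(\nu)=(-1)^j\chi(\lambda)$.
\end{Prop}

\pf
Suppose that $\nu$ occurs in degree $a$. After a shift, choose $P$ which is $j$-adapted to $\nabla(\nu,a)$, and use the notation of Proposition~\ref{linear}. Consider the graded $\Gamma$-modules $F$ such that $e'F_m\neq0$ implies $\chi(e')=(-1)^m\chi(e)$. By Lemma~\ref{sign}, this class contains $\Gamma e$ and is closed under projective covers. It is clearly closed under graded subquotients. So it contains all terms of the minimal resolution of $\Theta$. By \eqref{adj}, \eqref{dual} and Proposition~\ref{linear}\,(a), the $j$-th term has a generator of degree $j$ at an idempotent $e'$ with $L_{e'}\cong L(\lambda,b)$.
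\epf

In the next statement $(\cC,V)$ is the original pair.

\begin{Thm}\label{parity}
Let $B$ be a Nichols algebra of finite length in a nondegenerate unitary braided fusion category. If a simple object occurs in both $\Tor_j^B(\one,\one)$ and $\Tor_{j'}^B(\one,\one)$, then $j\equiv j'\pmod 2$.
\end{Thm}

\pf
Suppose that $\nu$ occurs in them in degrees $n$ and $n'$. Pass to $(\cC',V')$ as in \S\,\ref{enlarge}. Since $\xi$ has trivial double braiding with $V'$, we have $L(\xi^s,0)=\xi^s$ for all $s$. By Proposition~\ref{chi},
$$(-1)^j\chi(\nu\boxtimes\xi^{n+s})=\chi(\xi^s)=(-1)^{j'}\chi(\nu\boxtimes\xi^{n'+s})\, .$$
Taking the product over $s\in\mathbb Z/p$ gives $(-1)^{pj}=(-1)^{pj'}$, and $p$ is odd.
\epf

\section{Modules annihilated by $N$}\label{sec-add}

The following theorem is the reason why deformations of Galois objects are unobstructed.

\begin{Thm}\label{additive}
Let $M$ be a module with a finite filtration whose quotients $\nabla_1,\ldots,\nabla_s$ are of the form $\nabla(\nu,a)$. If $N_M=0$, then for every simple module $L$ and every $j$,
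$$\dim\Ext^j(L,M)=\sum_{r=1}^s\dim\Ext^j(L,\nabla_r)\, .$$
\end{Thm}

\pf
After a shift, choose $P$ which is $(j+1)$-adapted to all $\nabla_r$. The $\Gamma$-module $F=h(M)^*$ is annihilated by $N$ and is filtered by the modules $\Theta_r=h(\nabla_r)^*$. By the horseshoe lemma, \eqref{dual} applies to $M$. So we must prove that $\dim\Tor_j^\Gamma(h(L),-)$ is additive on this filtration. We may assume that $F$ belongs to a single block; let $\ell$ be the value of $\ell_e$ there.

Filter $F$ by $F^k=\Gamma_{\geq k}F$. By Proposition~\ref{HL}\,(b), in this block every element of degree $>\ell$ is a multiple of $N$. Hence $F^{\ell+1}=0$.

Let $\Theta\subset F$ be the first of the $\Theta_r$ in the filtration. We claim that
\begin{equation}\label{strict}
\Theta\cap F^k=\Theta_{\geq k}\, .
\end{equation}
The inclusion $\supset$ holds because $\Theta$ is generated in degree $0$. Conversely, let $x\in\Theta\cap F^k$ be nonzero, with lowest component $x_m$. By Proposition~\ref{linear}\,(b), $\Theta$ vanishes in degrees $>\ell$, and $\Gamma x_m$ contains the socle, which lies in degree $\ell$. Therefore
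$$0\neq\Gamma_{\ell-m}\,x_m=\Gamma_{\ell-m}\,x\subset F^{\ell-m+k}\, .$$
Thus $m\geq k$, which proves \eqref{strict}.

We get an exact sequence $0\to\Theta\to\gr F\to\gr(F/\Theta)\to0$. By induction on $s$, the graded module $\gr F$ is filtered by the $\Theta_r$, all generated in degree $0$. By Proposition~\ref{linear}\,(a), the connecting maps of $\Tor^\Gamma(h(L),-)$ for this filtration join different degrees, so they vanish. Hence the dimension of $\Tor_j^\Gamma(h(L),\gr F)$ is the required sum. Moreover $\Tor_l^\Gamma(h(L),\gr F)$ is concentrated in degree $l$ for $l\leq j+1$.

Finally, consider the spectral sequence from $\Tor^\Gamma(h(L),\gr F)$ to $\Tor^\Gamma(h(L),F)$. Its differentials lower the homological degree by one and raise the internal degree. Those entering or leaving $\Tor_j$ are therefore zero.
\epf

\section{Hopf algebras with unitary coradical}\label{sec-structure}

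In this section $\cC$ is any nondegenerate unitary braided fusion category. For a connected Hopf algebra $R$ in $\cC$, let $\mathrm P(R)$ be its primitive part, $\mathrm Q(R)=R^+/(R^+)^2$, and $\gr R$ the graded Hopf algebra attached to its coradical filtration. The next two proofs combine Theorem~\ref{parity} with ideas from \cite{AKM} and \cite{Me2}.

\begin{Lem}\label{rigid}
If $R$ has finite length and $\gr R\cong\mathfrak B(V)$, then $R\cong\mathfrak B(V)$.
\end{Lem}

\pf
The inclusion of $V=\mathrm P(R)$ extends to a surjective Hopf algebra morphism $\varphi:T(V)\to R$. Suppose that $\varphi$ kills the relations $\mathfrak r$ of $\mathfrak B(V)$ in degrees $<n$. Since $\mathfrak r$ is a graded coideal, $\varphi(\mathfrak r_n)\subset\mathrm P(R)$. So $\varphi$ induces a morphism $\Tor_2(\one)_n\to V=\Tor_1(\one)$, which is zero by Theorem~\ref{parity}. By induction $\varphi$ factors through $\mathfrak B(V)$, and we conclude by comparing lengths.
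\epf

\begin{Prop}\label{Nichols}
Every graded connected Hopf algebra $R$ of finite length in $\cC$ is isomorphic, as a Hopf algebra, to the Nichols algebra of $\mathrm P(R)$.
\end{Prop}

\pf
Fix the length of $R$ and use descending induction on the length of $\mathrm P(R)$. The primitive part of $R'=\gr R$ is $R'_1=\mathrm P(R)$. If $R'$ is generated in degree one, it is a Nichols algebra, and Lemma~\ref{rigid} applies.

Otherwise $\mathrm Q(R')$ is longer than $\mathrm P(R')$. The dual of $R'$ has primitive part $\mathrm Q(R')^*$, so it is a Nichols algebra by induction. But for a Nichols algebra $\mathrm P\cong\mathrm Q$. Dualizing gives $\mathrm Q(R')\cong\mathrm P(R')$, a contradiction.
\epf

Two-cocycles will always be normalized and convolution invertible. For a two-cocycle $\beta$ on $H$, the cocycle deformation $H^\beta$ is the coalgebra $H$ with the product
$$x\cdot y=\sum\beta(x_{(1)},y_{(1)})\,x_{(2)}y_{(2)}\,\beta^{-1}(x_{(3)},y_{(3)})\, .$$
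The map $\tau\mapsto\tau*\beta$ is a bijection from the two-cocycles of $H^\beta$ onto those of $H$.

\begin{Thm}\label{structure}
Let $H$ be a finite-dimensional Hopf algebra with unitary coradical $K$. Then $\gr H\cong\mathfrak B(V)\#K$ for a Yetter--Drinfeld module $V$ over $K$, and $H$ is a cocycle deformation of $\gr H$.
\end{Thm}

\pf
Let $\cC$ be the category of Yetter--Drinfeld modules over $K$. We have $\gr H=R\#K$, where $R$ is a coradically graded connected Hopf algebra in $\cC$. By Proposition~\ref{Nichols}, $R=\mathfrak B(V)$ with $V=R_1$.

The main theorem of \cite{AAM} states the following. If the third Hochschild cohomology group of $R$ in $\cC$ with trivial coefficients vanishes, then $H$ is a cocycle deformation of $R'\#K$ for a connected bialgebra $R'$ in $\cC$ with $\gr R'\cong R$. As $\cC$ is semisimple, this group is $\Hom_{\cC}(\Tor_3(\one),\one)$. It vanishes by Theorem~\ref{parity}, because $\one=\Tor_0(\one)$. Finally $R'\cong R$ by Lemma~\ref{rigid}.
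\epf

The following was conjectured in \cite[\S\,5.11]{EGNO}.

\begin{Cor}
Every pointed finite tensor category over $\CC$ is generated by objects of length at most two.
\end{Cor}

\pf
Such a category consists of the comodules over a finite-dimensional pointed coquasi-Hopf algebra $H$. By \cite{AP}, $\gr H$ is the bosonization of a coradically graded Hopf algebra $R$ in the Drinfeld center of a pointed fusion category. This center is unitary, so $R$ is generated in degree one by Proposition~\ref{Nichols}. Hence $H$ is generated by the term $H_1$ of its coradical filtration, which is spanned by coefficients of comodules of length at most two.
\epf

\section{The universal Galois extension}\label{sec-universal}

Let $H$ be a finite-dimensional Hopf algebra with unitary coradical $K$.

\subsection{The scheme of cocycles}

The two-cocycles $\sigma:H\times H\to R$ with values in commutative algebras $R$ are the points of an affine scheme $Z^2(H)$ of finite type. As in \cite{AK}, each $\sigma$ defines the twisted algebra $R\otimes{}^\sigma H$, with product
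$$x\cdot_\sigma y=\sum\sigma(x_{(1)},y_{(1)})\,x_{(2)}y_{(2)}\, .$$
These algebras are exactly the cleft central $H$-Galois extensions of $R$.

\begin{Prop}\label{smooth}
If $H=\mathfrak B(V)\#K$, then $Z^2(H)$ is smooth at the trivial cocycle $\eps$.
\end{Prop}

\pf
The grading of $H$ induces one on the coordinate ring $\mathcal O$ of $Z^2(H)$, and the maximal ideal $\mathfrak m$ of $\eps$ is graded. Fix $k\geq1$, let $\Lambda=\mathcal O/\mathfrak m^k$, and let $\sigma$ be the tautological cocycle with values in $\Lambda$. Then $H'=(\Lambda\otimes H)^\sigma$ is a graded Hopf algebra over $\Lambda$, free as a $\Lambda$-module, with special fibre $H$.

\emph{Step 1: a commutative algebra.} With the adjoint action and the regular coaction, $H'$ is a braided commutative algebra in the category of Yetter--Drinfeld modules over $H'$. It is the image of the trivial module $\Lambda$ under the exact right adjoint of the functor forgetting the coaction. Twisting is a $\Lambda$-linear braided equivalence between the Yetter--Drinfeld modules over $H'$ and over $\Lambda\otimes H$ \cite{MO}. It turns $H'$ into a braided commutative algebra $M$ in $\Ygr$, which is the twisted algebra with its Miyashita--Ulbrich action. By adjunction,
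\begin{equation}\label{HH}
\Ext^j_{H'}(\Lambda,\Lambda)\cong\Ext^j_{\cY}(\one,M)\, .
\end{equation}
For $k=1$ the module $M$ is $I(K)$, where $K$ is the adjoint Yetter--Drinfeld module over $K$. This is a direct sum of modules $\nabla(\nu,0)$. In general, the powers of $\mathfrak m$ give a filtration of $M$ by $\dim\Lambda$ shifts of $I(K)$.

\emph{Step 2: $N$ vanishes on $M$.} Here $N$ is defined through the embedding \eqref{embed}. The product $\mu$ of $M$ satisfies $\mu\circ c^2=\mu$. So by \eqref{Nprim}, $N_M$ is a derivation. It is $\Lambda$-linear, since it vanishes on the semisimple submodule $\Lambda\cdot1$. It therefore corresponds to a $\Lambda$-linear colinear derivation $\partial$ of $H'$, which is determined by the $\eps$-derivation $\eps\partial:H'\to\Lambda$. There is no nonzero $\eps$-derivation $H\to\CC$, because a finite-dimensional Hopf algebra in characteristic zero, here $H^*$, has no nonzero primitive element. Filtering $\Lambda$ by the powers of $\mathfrak m$, we get $\eps\partial=0$. Hence $N_M=0$.

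\emph{Step 3: conclusion.} By Theorem~\ref{additive} and \eqref{HH},
\begin{equation}\label{length}
\dim\Ext^j_{H'}(\Lambda,\Lambda)=\dim\Lambda\cdot\dim\Ext^j_H(\CC,\CC)\qquad\text{for all }j\, .
\end{equation}
The left-hand side is the cohomology of the normalized bar cochain complex $F^\bullet$ of $H'$, whose terms are finite free $\Lambda$-modules. Write $F^\bullet$ as the sum of a contractible complex and a minimal one. The $j$-th term of the latter has rank $\dim\Ext^j_H(\CC,\CC)$, so \eqref{length} forces its differentials to vanish. Thus $d:F^2\to F^3$ is the direct sum of an isomorphism and a zero map.

For a $\Lambda$-module $W$, the lifts of $\sigma$ to the square-zero extension $\Lambda\oplus W$ are the cocycles $(\eps+g)*\sigma$ with $g\in\Ker(d\otimes\id_W)$. So $\Omega_{\mathcal O}\otimes_{\mathcal O}\Lambda$ is the cokernel of the transpose of $d$, and it is free over $\Lambda$. As $k$ is arbitrary, the module of differentials $\Omega_{\mathcal O}$ is free at $\mathfrak m$. In characteristic zero this implies smoothness.
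\epf

\subsection{The main theorem}

By Ocneanu rigidity \cite[\S\,9.1]{EGNO}, there are finitely many $K$-Galois objects up to isomorphism. Let $E={}^\alpha K$ be one of them.

\begin{Lem}\label{extend}
The cocycle $\alpha$ extends to a two-cocycle $\beta$ on $H$ such that $H_E=H^\beta$ is of the form $\mathfrak B(V_E)\#K^\alpha$.
\end{Lem}

\pf
By Theorem~\ref{structure} there is a cocycle $\beta_1$ such that $H^{\beta_1}$ is coradically graded. Let $\tau$ be the pullback of the cocycle $\alpha*\beta_1^{-1}$ of $K^{\beta_1}$ along the projection $H^{\beta_1}\to K^{\beta_1}$. Then $\beta=\tau*\beta_1$ extends $\alpha$, and $H^\beta$ is coradically graded. Its coradical $K^\alpha$ has the same category of Yetter--Drinfeld modules as $K$, so Theorem~\ref{structure} applies to it.
\epf

An \emph{$E$-framing} of a central $H$-Galois extension $A$ is a morphism of comodule algebras $E\to A$.

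\begin{Thm}\label{universal}
Let $H$ be a finite-dimensional complex Hopf algebra with unitary coradical $K$.

(a) The scheme $Z^2(H)$ is smooth.

(b) For each $K$-Galois object $E$ there are a polynomial algebra $S_E$ in $\dim H^2(H_E,\CC)$ variables and an $E$-framed cleft central $H$-Galois extension $\cA_E$ of $S_E$ with the following property. For every commutative algebra $R$ and every $E$-framed central $H$-Galois extension $A$ of $R$, there is a unique algebra morphism $S_E\to R$ such that
$$A\cong R\otimes_{S_E}\cA_E$$
as framed extensions of $R$. This isomorphism is unique as well.

(c) The isomorphism classes of $H$-Galois objects are in bijection with
$$\coprod_E\ H^2(H_E,\CC)/\Aut(E)\, ,$$
where the finite group $\Aut(E)$ acts linearly.
\end{Thm}

\pf
Twisting comodule algebras by the cocycle $\beta$ of Lemma~\ref{extend} turns $H$-Galois extensions into $H_E$-Galois extensions, bijectively and compatibly with base change \cite[\S\,1]{KS}. It turns $E$ into the trivial Galois object $K^\alpha$. So we may assume that $H=\mathfrak B(V)\#K$ and $E=K$.

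Let $\mathsf X\subset Z^2(H)$ be the closed subscheme of cocycles which are trivial on $K\times K$. Its coordinate ring is generated by elements of positive degree. Thus the action of $\CC^\times$ coming from the grading contracts $\mathsf X$ to $\eps$.

(a) The smooth locus of $Z^2(H)$ is open, stable under $\CC^\times$, and contains $\eps$ by Proposition~\ref{smooth}. Hence it contains $\mathsf X$. Every complex point of the original scheme becomes a point of $\mathsf X$ after the reduction above, taking for $\alpha$ its restriction to $K$.

(b) Let $A$ be a framed extension of $R$. It is finitely generated projective over the central subalgebra $R$, hence faithfully flat, hence injective as an $H$-comodule \cite{Sch}. So the framing extends to a colinear map $H\to A$. This map is convolution invertible, because its restriction to the coradical is. Therefore $A\cong R\otimes{}^\sigma H$ as a framed extension, for some $\sigma\in\mathsf X(R)$.

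Let $\mathsf U$ be the unipotent group of linear forms on $H$ which agree with $\eps$ on $K$. It acts on $\mathsf X$ by
$$(g\cdot\sigma)(x,y)=\sum g(x_{(1)})\,g(y_{(1)})\,\sigma(x_{(2)},y_{(2)})\,g^{-1}(x_{(3)}y_{(3)})\, .$$
The framed isomorphisms $R\otimes{}^{\sigma'}H\to R\otimes{}^\sigma H$ are the maps $x\mapsto\sum g(x_{(1)})\,x_{(2)}$ with $g\in\mathsf U(R)$ and $\sigma'=g\cdot\sigma$ \cite[Chap.~7]{Mo}. It is thus enough to find an affine space $\mathsf Y\subset\mathsf X$ of the right dimension such that the action map $\mathsf U\times\mathsf Y\to\mathsf X$ is an isomorphism.

By Proposition~\ref{smooth}, applied also with $V=0$, both $Z^2(H)$ and $Z^2(K)$ are smooth at $\eps$. The restriction map between them has a section, given by the projection $H\to K$. So its fibre $\mathsf X$ is smooth at $\eps$. A positively graded algebra which is regular at its augmentation ideal is a polynomial algebra on homogeneous generators. Hence $\mathsf X$ is a vector space on which $\CC^\times$ acts linearly with positive weights.

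The tangent space of $\mathsf X$ at $\eps$ consists of the normalized Hochschild two-cocycles vanishing on $K\times K$. The differential of the orbit map $\mathsf U\to\mathsf X$ is, up to sign, the Hochschild coboundary. It is injective because $H^1(H,\CC)=0$, and its cokernel is $H^2(H,\CC)$ because $H^2(K,\CC)=0$. Let $\mathsf Y\subset\mathsf X$ be a graded linear subspace complementary to its image. Then $\mathsf U\times\mathsf Y\to\mathsf X$ is an equivariant map between affine spaces with positive weights, and its differential at the origin is bijective. By the graded Nakayama lemma it is an isomorphism. We take for $S_E$ the coordinate ring of $\mathsf Y$, and for $\cA_E$ the algebra twisted by the tautological cocycle.

(c) An $H$-Galois object $A$ with coaction $\delta$ contains the $K$-Galois object $E=\delta^{-1}(A\otimes K)$, and its $E$-framings form a single orbit under $\Aut(E)$. After our reduction, $\Aut(E)$ is the finite group of characters of $K$. Regarded as characters of $H$, its elements act on $\mathsf X$ by the formula above. This action fixes $\eps$, commutes with $\CC^\times$ and normalizes $\mathsf U$. We may therefore choose the linear structure of $\mathsf X$ and the subspace $\mathsf Y$ to be invariant. Then $\mathsf Y\cong H^2(H,\CC)$ equivariantly, and (c) follows from (b).
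\epf

\begin{Rem}
Since $K^\alpha$ is semisimple, $H^2(H_E,\CC)$ is the space of $K^\alpha$-invariant linear forms on the minimal relations $\mathfrak r/(V_E\mathfrak r+\mathfrak rV_E)$ of $\mathfrak B(V_E)$. So there is one free parameter for each invariant minimal relation, and these parameters satisfy no equation.

Characteristic zero is needed. For the group algebra of $(\mathbb Z/p)^2$ in characteristic $p$, the nonreduced scheme $\mu_p$ is a retract of $Z^2(H)$. We do not know whether $Z^2(H)$ is smooth for every finite-dimensional complex Hopf algebra.
\end{Rem}

\section{The Sweedler algebra}\label{Sweedler}

The Sweedler algebra $H_4$ is generated by a grouplike element $x$ and a skew-primitive element $y$, with $x^2=1$, $y^2=0$ and $xy+yx=0$. Its coradical $K=\CC[\mathbb Z/2]$ has only the trivial Galois object. The Nichols algebra has one minimal relation, $y^2$, which is invariant. The universal extension is
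$$S_K=\CC[s]\ \subset\ \cA_K=S_K\langle x,y\rangle\,/\,(x^2-1,\ y^2-s,\ xy+yx)\, ,$$
and $\Aut(K)=\mathbb Z/2$ acts trivially on $s$.

In \cite[\S\,10]{AK} the Galois objects $A_{a,b,c}$ are given by $x^2=a$, $xy+yx=b$, $y^2=c$. Replacing $x$ by $x/\sqrt a$ and $y$ by $y-bx/2a$ shows that $A_{a,b,c}$ is the fibre of $\cA_K$ at
$$s=-\frac{b^2-4ac}{4a}\, .$$
Thus the invariant of forms found in \cite{AK} is, up to a scalar, the coordinate on the base of the universal extension. Each of the versal families constructed there lies over a single point of this base.

\end{document}
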